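\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem*{thm1}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem*{ques}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Fr}{\mathrm{Fr}\,}
\newcommand{\inte}{\operatorname{int}}

\title{Totally geodesic surfaces in knot complements and homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\geq 2$, infinitely many hyperbolic knot complements in $S^3$, and infinitely many hyperbolic integral homology spheres, contain a closed embedded totally geodesic surface of genus $g$. The number of disjoint surfaces can be made arbitrarily large, and the knots can be placed in any closed orientable $3$--manifold.
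\end{abstract}

\maketitle

\section{Introduction}

A surface in a finite-volume hyperbolic $3$--manifold is \emph{totally geodesic} if its preimage in $\mathbb{H}^3$ is a union of planes. If such a surface is embedded and separating, then by Mostow rigidity the topology of each side determines a hyperbolic structure on it, and the two structures must agree exactly. Doubling produces this coincidence at once, but it also produces homology. It is much harder to arrange in a topologically simple manifold, and in 1992 Menasco and Reid proposed that knots in $S^3$ never achieve it \cite{MR}.

\begin{conj}[Menasco--Reid]
A closed totally geodesic surface cannot be embedded in the complement of a hyperbolic knot in $S^3$.
\end{conj}

The conjecture holds for alternating knots \cite{MR}, Montesinos knots \cite{Oe}, $3$--bridge knots \cite{IO} and several other classes. In the opposite direction, Leininger found closed surfaces in knot complements with principal curvatures arbitrarily near $0$, and recorded Reid's question whether totally geodesic examples exist for knots in integral or rational homology spheres \cite{Le}. DeBlois answered the rational case with an infinite family of knots, and also gave infinitely many closed rational homology spheres containing embedded totally geodesic surfaces \cite{DeB}.

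The conjecture was recently disproved by DeBlois, Gharagozlou and Hoffman \cite{DGH}. By a computer search among covers of prism orbifolds, they found four knot complements in $S^3$ containing closed embedded totally geodesic surfaces. We know of no other examples. Here we show that there are infinitely many, and that neither the genus of the surfaces, nor their number, nor the ambient manifold is an obstruction.

\begin{thm}\label{cusped}
Let $M$ be a closed connected orientable $3$--manifold, for instance $S^3$, and let $g_1,\dots,g_k\geq 2$ be integers, not necessarily distinct. There are infinitely many hyperbolic knot complements in $M$ that contain disjoint closed embedded totally geodesic surfaces of genera $g_1,\dots,g_k$.
\end{thm}

The closed examples of \cite{DeB} all have torsion in their first homology, and to our knowledge no integral homology sphere with an embedded totally geodesic surface was known. Here too there is no obstruction.

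\begin{thm}\label{closed}
Let $H$ be a finitely generated abelian group, for instance the trivial group, and let $g_1,\dots,g_k\geq 2$. There are infinitely many closed orientable hyperbolic $3$--manifolds with first homology $H$ that contain disjoint embedded totally geodesic surfaces of genera $g_1,\dots,g_k$.
\end{thm}

As in \cite{AS} and \cite{DGH}, the surfaces are held totally geodesic by the rigidity of triangle groups. We build irregular branched coverings with alternating monodromy group, and show that they are flexible enough for the topology of the covering space to be prescribed. To change that topology we lift braids to Dehn twists, an idea due to Hilden and Montesinos \cite{Hi,Mo} and developed by Berstein and Edmonds \cite{BE}. Hyperbolicity comes from Myers' excellent tangles \cite{My}. Section~\ref{sec2} sets up the coverings and proves Theorem~\ref{closed}. Section~\ref{sec3} proves Theorem~\ref{cusped}, and the last section says what the method leaves open.

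Throughout, manifolds are orientable and permutations act on the right. A manifold with boundary is called \emph{hyperbolic} if it has a complete finite-volume hyperbolic metric with totally geodesic boundary.

\section{Theorem \ref{closed}}\label{sec2}

A \emph{turnover} $S(p,q,r)$ is a hyperbolic sphere with three cone points of orders $p,q,r$, where order $\infty$ means a cusp. Its metric is unique, and it has a reflection fixing the three points. A \emph{block} is a compact hyperbolic $3$--manifold that embeds in $S^3$ and whose boundary is connected and covers a turnover isometrically. Thurston's knotted Y \cite{Th} is a block of genus $2$. The hyperbolic structures in the next proof generalize his, as in \cite{FMP}; what we need in addition is the embedding in $S^3$.

\begin{lem}\label{blocks}
For every $g\geq 2$ there is a block whose boundary has genus $g$.
\end{lem}

\begin{proof}
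We use special polyhedra, the $2$--complexes dual to ideal triangulations \cite{Mat}. The sphere $S^3$ has two triangulations with a single tetrahedron $0123$. In both, $012$ is glued to $013$. The face $023$ is glued to $231$ in the first and to $123$ in the second. The dual polyhedra $Q,Q'\subset S^3$ have one vertex each, and have two and three regions respectively. In each, the three wings of the triple line dual to $012$ lie in regions $x,x,y$ with $x\neq y$.

Let $Z\subset S^3$ be a connected special polyhedron with two regions. Some triple line of $Z$ has wings in regions $a,b,c$ with $a\neq b$. Form the connected sum of $(S^3,Z)$ with $(S^3,Q)$ or $(S^3,Q')$ at points of these triple lines, joining $a,b,c$ to $x,x,y$. The four regions $a,b,x,y$ are joined along three arcs in the pattern of a tree, so they form one disc. The result is a special polyhedron in $S^3$ with one more vertex than $Z$. It has one region if $Q$ was used and two if $Q'$ was used.

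Start from $Q$, sum $g-2$ times with $Q'$, and then sum once with $Q$. A regular neighbourhood $A\subset S^3$ of the result has an ideal triangulation with $g$ tetrahedra and one edge. Regular truncated tetrahedra with dihedral angle $\pi/3g$ make $A$ hyperbolic. Its boundary is tiled by $4g$ equilateral triangles with two vertices, each of valence $6g$, so it covers $S(2,3,6g)$. If $\partial A$ had two components the edge would join them, which is impossible for all three sides of a face. So $\partial A$ is connected, and $\chi(\partial A)=2-2g$.
\end{proof}

Theorem~\ref{closed} now follows from a more precise statement. Repeating blocks in the list makes the volume arbitrarily large, and so gives infinitely many examples.

\begin{thm1}
For any blocks $A_1,\dots,A_k$ and any finitely generated abelian group $H$, there is a closed hyperbolic $3$--manifold with first homology $H$ containing disjoint isometric copies of $A_1,\dots,A_k$.
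\end{thm1}

We will attach copies of the blocks to a manifold $N$ that covers an orbifold bounded by turnovers. We first construct such coverings, then explain how to make them hyperbolic, and finally adjust their homology. Cusps are allowed in the first two steps, for use in Section~\ref{sec3}.

\emph{Boundary data of degree $d$} consist of turnovers $S_1,\dots,S_k$ and $d$--fold orbifold coverings $F_i\to S_i$ by surfaces, possibly disconnected. We regard punctures as marked points of closed surfaces. We require that $d\geq24$ be a multiple of $12$, and that over each cone point or cusp the number of points of each local degree be even. We choose a pairing of these points that preserves local degree.

Remove $k$ open balls from $S^3$ and identify the boundary spheres with the $S_i$. Close to each sphere draw a planar wheel. It has three spokes, issuing from the three special points and labelled by their orders, and a rim labelled $2$. Interrupt each of the three arcs of the rim by two bigons, each with sides labelled $2$ and $3$, and give the edge between the two bigons the label $3$. Call the resulting labelled graph $\Gamma$, and call this its \emph{standard embedding}. Its vertices have types $(2,2,n)$, $(2,2,3)$ and $(2,3,3)$. The bigons are there for the following reason.

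\begin{fact}\label{kill}
Consider a quotient of the fundamental group of a complement of $\Gamma$, in which $\mu^n=1$ whenever $\mu$ is a meridian of an edge labelled $n<\infty$. Suppose that in this quotient the two edges leaving each bigon have conjugate meridians, up to inversion. Then every meridian is trivial in it.
\end{fact}

Indeed, the edges leaving a bigon have coprime labels, so their meridians die. The same argument then applies to the sides of the bigon. The meridian of a spoke is a product of two rim meridians. Note that the conjugacy hypothesis holds for the standard embedding, and holds in abelian quotients for every embedding.

Now let $X$ be any compact connected oriented $3$--manifold with boundary $\bigsqcup S_i$ that contains a copy of $\Gamma$. Let $C$ be the union of the closed edges labelled $\infty$. The labels make $X-C$ an orbifold. A $d$--fold covering $p\colon N\to X$ by a manifold, branched over $\Gamma$, is \emph{admissible} if it restricts to the given data over $\partial X$, is an orbifold covering over $X-C$, and has monodromy group $\Alt(d)$. Surgery on a knot in $X-\Gamma$ with trivial monodromy lifts to $N$ and preserves admissibility.

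\begin{lem}\label{exist}
Let $U$ be a regular neighbourhood of $\Gamma\cup\bigsqcup S_i$ in the standard embedding. For any boundary data, some manifold $X\supset U$ has an admissible covering in which the lifts of a spoke that start at paired points end at a common point.
\end{lem}

\begin{proof}
We first define the covering over $U$. Let $\sigma$ be the monodromy of a spoke, which is given by the boundary data. For paired cycles $c,c'$ of $\sigma$ of length $w$, name their letters $(c,t)$ and $(c',t)$, with $t\in\Z/w$, so that $\sigma$ adds $1$ to $t$. Let $a$ exchange $(c,t)$ with $(c',-t)$. Then $a$ and $a\sigma$ are involutions without fixed points, and we use them as the rim monodromies at the end of the spoke. Over this vertex, each pair of cycles gives a ball with a standard dihedral action. At the vertices of the bigons use free actions, on the $d$ sheets, of the vertex groups of orders $6$ and $12$.

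All these permutations are even. The monodromies at the two ends of an edge have the same cycle type, with repeated cycle lengths, so they are conjugate in $\Alt(d)$. The local coverings therefore fit together over $U$ with structure group $\Alt(d)$.

The restriction to the frontier of $U$ has a class in the bordism group $\Omega_2(B\Alt(d))=H_2(\Alt(d))=\Z/2$. Take an edge labelled $2$, with monodromy $a=(1\,2)(3\,4)\cdots$, and reglue the covering across it by $z=(1\,3)(2\,4)$. This adds the class of a torus with holonomies $a$ and $z$. That class is nonzero, since $a$ and $z$ lift to anticommuting elements of the double cover of $\Alt(d)$. So we may assume the class is zero. The covering then extends, unbranched, over a compact connected manifold bounded by the frontier of $U$. Adding $S^1\times S^2$ summands makes the monodromy surjective.
\end{proof}

\begin{fact}\label{rigid}
If $p$ is admissible and $N-p^{-1}(C)$ is hyperbolic, then its boundary metric is isotopic to the one pulled back from the turnovers.
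\end{fact}

To see this, pass to a finite cover that is regular over $X-C$. By Mostow--Prasad rigidity, applied to the double, its deck transformations are homotopic to isometries. So the marked structure on each boundary component is fixed by the stabilizer of that component. The fixed set of the stabilizer is the Teichm\"uller space of a turnover, which is a point.

We turn to hyperbolicity. Consider pairs $(V,P)$, where $V$ is a compact $3$--manifold and $P\subset\partial V$ is a union of disjoint annuli and tori. The components of the rest of $\partial V$ are \emph{faces}, and we assume they have negative Euler characteristic. The pair is hyperbolic if $V-P$ is. In that case a $\pi_1$--injective map of an annulus, with ends in faces or in $P$, is homotopic rel boundary into $P$ if both ends lie in $P$. It is homotopic into a single face if one end is a nonperipheral curve of that face.

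\begin{lem}\label{glue}
Let $(T,P_T)$ be hyperbolic. Let $(R,P_R)$ be irreducible with $\pi_1$--injective faces, and suppose each $\Z^2$ in $\pi_1R$ is conjugate into $P_R$. Glue $T$ to $R$ along a nonempty union $F$ of faces, so that the result is connected. If every $\pi_1$--injective annulus in $R$ with ends in $\partial R-\inte F$ is homotopic rel boundary into $\partial R-\inte F$, then $(T\cup R,P_T\cup P_R)$ is hyperbolic.
\end{lem}

\begin{proof}
Write $P=P_T\cup P_R$. The double of $T\cup R$ along its faces is built from copies of $T$ and $R$ glued along $\pi_1$--injective surfaces, so it is Haken. By Thurston's hyperbolization theorem \cite{Mor} and rigidity, it suffices to homotope any $\pi_1$--injective torus into the boundary of the double.

Arrange that the preimage of the faces of the pieces consists of essential circles, as few as possible. If there are none we are done. If a circle is nonperipheral in a face of $T$, the adjacent annulus in $T$ can be pushed across that face, against minimality. So the circles in $F$ are peripheral and can be slid into $P$. If a circle is nonperipheral in a remaining face of $R$, an adjacent annulus now has both ends in $\partial R-\inte F$. It is therefore homotopic into that face, again against minimality. So every circle can be slid into $P$, and then so can every annulus.
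\end{proof}

Let $p$ be admissible and let $e$ be an edge of $C$. If $C$ is empty, take instead $C=e$ to be a small unknotted circle in $X-\Gamma$. Let $\alpha$ be an arc that joins two points of $e$ and otherwise misses $\Gamma\cup C$. A regular neighbourhood $B$ of $\alpha$ is a ball meeting $e$ in two arcs $s_1,s_2$. Let $J\subset\inte B$ bound a disc that contains $\alpha$ and crosses each $s_i$ once. Let $J'\subset\partial B$ bound a disc that separates $s_1$ from $s_2$.

The next lemma adapts Myers' method to our coverings; compare \cite{Ka,PP}. We use his theorem \cite{My} in this form: a nonempty system of disjoint proper arcs in a ball is homotopic, rel endpoints, to one whose exterior is irreducible, boundary-irreducible, atoroidal and anannular. Such a system is called \emph{excellent}. Its exterior, together with the tubes about the arcs, is a hyperbolic pair.

\begin{lem}\label{hyp}
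After a homotopy of $\alpha$ rel endpoints in the complement of $\Gamma\cup C$, the manifold $N-p^{-1}(C\cup J\cup J')$ is hyperbolic.
\end{lem}

\begin{proof}
Let $X'$ be the exterior of $C$ and let $N'=p^{-1}(X')$. Triangulate $X'$ so that $\Gamma\cap X'$ is a subcomplex and each tetrahedron meets $\partial X'$ in a single simplex or not at all. Make $\alpha$ transverse to the $2$--skeleton, with its ends in different boundary triangles. By finger moves, make it cross each interior triangle at least three times. Then homotope it inside each tetrahedron to an excellent system. Each tetrahedron lifts homeomorphically to $N'$.

Let $E$ be the exterior of $p^{-1}(\alpha)$ in $N'$. The four-holed sphere $\partial B\cap X'$ consists of a tube about $\alpha$ and two pairs of pants. Take as faces of $E$ the preimages of these pants and the surfaces $E\cap\partial N$. The rest of $\partial E$ consists of annuli. Write $E=T\cup R$, where $R$ is a regular neighbourhood of the $2$--skeleton with its holes removed, and $T$ is the union of the excellent exteriors. They meet along a union $F$ of holed spheres, one for each tetrahedron.

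Let $\partial^\circ$ be $\partial N'$ with its holes removed; no component of it is a sphere or torus. An interior triangle with $r$ holes collapses to its boundary together with loops about any $r-1$ of the holes. So $R$ collapses to the union of $\partial^\circ$ and a graph. Hence $R$ is irreducible and $\pi_1R$ contains no $\Z^2$. A component of $F$ collapses to a subgraph together with at most one simplex, possibly once-holed, of $\partial^\circ$. So all faces of $R$ are $\pi_1$--injective.

The components of $\partial R-\inte F$ are, up to collars, those of $\partial^\circ$ and the tubes through the interior holes. Since $r\geq3$, the groups of any two of them are distinct factors in some free product decomposition of $\pi_1R$. Free factors are malnormal, and distinct factors contain no conjugate nontrivial elements. This gives the annulus hypothesis of Lemma~\ref{glue}, so $E$ is a hyperbolic pair.

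Finally, $B-(s_1\cup s_2\cup J\cup J')$ is the complement of the Borromean rings cut along a twice-punctured disc. It is hyperbolic, because such a disc is totally geodesic \cite{Ad}. So is its preimage, which we glue to $E$ along the preimages of the pants using Lemma~\ref{glue}.
\end{proof}

By the hyperbolic Dehn surgery theorem \cite{Th}, applied to the double, all sufficiently long fillings of the torus cusps in Lemma~\ref{hyp} are again hyperbolic.

It remains to control homology. The \emph{type} of a framed knot in a closed oriented manifold $Y$ is its homology class $h$ together with, when $h$ is torsion, its self-linking number $r\in\mathbb{Q}$. One can steer $H_1(Y)$ by prescribing only the types of successive surgeries. If $h$ is primitive modulo torsion, surgery replaces $H_1(Y)$ by $H_1(Y)/\langle h\rangle$. This lowers the Betti number and preserves the torsion. If $H_1(Y)$ is finite and $h\neq0$, choose the framing with $0\leq r<1$. Surgery multiplies the order of the torsion by $r$ if $r\ne0$, and divides it by the square of the order of $h$ if $r=0$. Finitely many such steps kill $H_1(Y)$. After that, surgeries with $h=0$ and $r=n$ add summands $\Z/n\Z$, so any group $H$ can be reached.

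For the rest of the section, let $F_i$ be an even number of copies of $\partial A_i$. Choose these numbers so that the coverings $F_i\to S_i$ have a common degree $d\geq 24$ divisible by $12$. For an admissible $p\colon N\to X$, let $\bar X$ be $X$ capped with balls and let $\bar N$ be $N$ capped with blocks.

\begin{lem}\label{homology}
Suppose $\bar X$ is an integral homology sphere, and let $\kappa$ be a framed knot in $\bar N$. There is a knot $L\subset X-\Gamma$ with trivial monodromy and framing $1$ such that surgery on $p^{-1}(L)$ has the same effect on $H_1(\bar N)$ as surgery on a knot of the type of $\kappa$.
\end{lem}

\begin{proof}
Let $\Fr$ denote the oriented frame bundle. A framed knot gives a loop in this bundle. The homology class of the loop determines that of the knot and, in the torsion case, the self-linking number modulo $2$.

Let $G$ be the fundamental group of the frame bundle of the orbifold $X$. Since $H_1(X-\Gamma)$ is generated by meridians, Fact~\ref{kill} shows that $H_1(G)$ is generated by the loop in the fibre. That loop is a commutator in the binary tetrahedral group at a $(2,3,3)$ vertex. So $H_1(G)=0$.

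Let $G_0$ be the kernel of $G\to\Alt(d)$, let $G_1=\pi_1(\Fr N)$ be the stabilizer of the first sheet, and put $\mathcal H=H_1(\Fr\bar N)$. A block $A$ lies in $S^3$, so $H_1(\partial A)\to H_1(A)$ is onto. Hence $G_1\to\mathcal H$ is onto. Each $\gamma\in G_0$ has $d$ lifts, with classes $\gamma_1,\dots,\gamma_d\in\mathcal H$, and conjugating $\gamma$ permutes them.

We claim that the subgroup $\mathcal H'$ generated by all the differences $\gamma_i-\gamma_j$ is $\mathcal H$. The map $\gamma\mapsto\gamma_1$ induces $\theta\colon G_0/[G,G_0]\to\mathcal H/\mathcal H'$. It is onto because $G_1/G_0=\Alt(d-1)$ is perfect. In
\[ H_2(\Alt(d-1))\longrightarrow H_2(\Alt(d))\longrightarrow G_0/[G,G_0] \]
the first map is an isomorphism, and the second is onto by the five-term exact sequence, since $H_1(G)=0$. The five-term sequence for $G_0\lhd G_1$ shows that $\theta$ vanishes on the image. So $\theta=0$, which proves the claim.

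If $u,v$ are $3$--cycles with exactly one common letter, the matrix $(u-1)(v-1)$ has the form $(\mathbf e_a-\mathbf e_b)(\mathbf e_i-\mathbf e_j)^{T}$. By $2$--transitivity, every matrix of this form comes from the augmentation ideal of $\Z[\Alt(d)]$. With the claim, this shows that every tuple in $\mathcal H^d$ with sum zero arises from some $\gamma\in[G,G_0]$.

Multiply a small unknot with framing $1$ by a suitable such product of commutators. We get a framed knot $L\subset X-\Gamma$ with trivial monodromy and odd framing, whose lifts $L_1,\dots,L_{d-1}$ have any classes we wish in $\mathcal H$. Give $L_1$ the class of $\kappa$, give $L_2,\dots,L_{d-2}$ that of an unknot with framing $1$, and give $L_{d-1}$ that of an unknot with framing $0$. An even change makes the framing of $L$ equal to $1$.

Measure linking numbers with $L_2,\dots,L_{d-1}$ using chosen Seifert surfaces. A crossing change of $L$ along an arc with monodromy $u$ adds $\pm(u+u^T)$ to the linking matrix. Using the matrices above with $b=j=d$, we can add to the first $d-1$ rows and columns any symmetric integer matrix with even diagonal. The framing of $L$ is unchanged, since the augmentation is zero. So we may assume that $L_1$ has the type of $\kappa$, that $L_1,\dots,L_{d-1}$ have pairwise linking number $0$, and that the framings of $L_2,\dots,L_{d-1}$ are $1,\dots,1,0$.

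The preimage of a Seifert surface for the framing curve of $L$ meets each $L_j$ algebraically once. So rows $2,\dots,d-1$ of the linking matrix sum to $1$. Thus $L_d$ has linking number $1$ with $L_{d-1}$ and $0$ with $L_2,\dots,L_{d-2}$. In homology, the surgery relations of $L_2,\dots,L_{d-2}$ kill their own meridians. That of $L_{d-1}$ kills the meridian of $L_d$, and that of $L_d$ eliminates the meridian of $L_{d-1}$. What remains is the homology of surgery on $L_1$.
\end{proof}

We can now prove the theorem. Take an admissible covering from Lemma~\ref{exist}. As $\Alt(d)$ is perfect, every class in $H_1(\bar X)$ is represented by a knot in $X-\Gamma$ with trivial monodromy. Surgeries on such knots make $\bar X$ an integral homology sphere. The surgeries of Lemma~\ref{homology} keep it one, and finitely many of them give $H_1(\bar N)\cong H$.

Apply Lemma~\ref{hyp} to a small circle $e$ and a chord $\alpha$ of it. After the homotopy, the graph $e\cup\alpha$ still has trivial monodromy. Choose $J$ so that $e$ crosses its disc once in each direction. Then every component of $p^{-1}(e\cup J\cup J')$ bounds a disc, and all the linking numbers vanish. So $1/n$ surgery on $e$, $J$ and $J'$ lifts to a surgery that preserves $H_1(\bar N)$, and for large $n$ it makes $N$ hyperbolic. By Fact~\ref{rigid} the blocks are attached to $N$ by isometries. This proves Theorem~\ref{closed}.

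\section{Theorem \ref{cusped}}\label{sec3}

As before, Lemma~\ref{blocks} and a comparison of volumes reduce Theorem~\ref{cusped} to a statement about blocks.

\begin{thm1}
For any blocks $A_1,\dots,A_k$ and any closed connected $3$--manifold $M$, there is a hyperbolic knot in $M$ whose complement contains disjoint isometric copies of $A_1,\dots,A_k$.
\end{thm1}

Here is the strategy. Along an edge labelled $\infty$ the branching need not be uniform. If most lifts of such an edge are unbranched, then reknotting the edge will realize any surgery on $N$. This gives hyperbolic tangles with prescribed boundary metric in any manifold. The two ends of each strand have the same local degree, so tangles glued compatibly with their coverings form a link with several components. To get a knot, we glue two of the tangles along a surface that covers the thrice-punctured sphere in two different ways. This step is in the spirit of the twisted doubles of \cite{DeB}. Tangles with rigid boundary are also used to join link components, in a different way, in \cite{LW}.

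In a covering of $S(\infty,\infty,\infty)$, say that a puncture has \emph{kind} $(i,w)$ if it lies over the $i$th cusp with local degree $w$.

\begin{prop}
Take boundary data of degree $d$ in which one turnover is $S(\infty,\infty,\infty)$ and the others, if any, are compact. Suppose that the monodromy $\sigma$ about the first cusp has a $4$--cycle and moves at most $d/6$ letters. Let $W$ be any compact connected $3$--manifold with boundary $\bigsqcup F_i$, and pair the punctures in any way that preserves kind. Then paired punctures can be joined by disjoint arcs in $W$ whose complement is hyperbolic, with the given metric on its boundary.
\end{prop}

Orient $W$. After composing with reflections of the turnovers where necessary, we may assume that the boundary coverings preserve orientation. We will use the relative Lickorish--Wallace theorem: two compact connected oriented $3$--manifolds with the same oriented boundary differ, rel boundary, by integral surgery on a link (see \cite{Ro}).

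Take $p\colon N\to X$ from Lemma~\ref{exist}. Let $e$ be the spoke at the first cusp, and let $X^\circ$ be the exterior of the other edges of $\Gamma$. Call a permutation a \emph{colour} if it has the cycle type of $\sigma$. The colours form one conjugacy class of $\Alt(d)$ and generate that group. They are exactly the monodromies of the meridians of $e$. So pushing a knot in $X^\circ$ across $e$ changes its monodromy at will, and every link in $X^\circ$ is isotopic to one with trivial monodromy.

By surgery on such a link we may assume that $X$ is the holed $3$--sphere, and that all of $\Gamma$ except $e$ is standardly embedded. By Fact~\ref{kill}, $\pi_1(X^\circ)$ is then normally generated by the elements $\mu^n$, where $\mu$ is a meridian of an edge labelled $n<\infty$.

From now on only $e$ will change. Let $D\subset X^\circ$ be a disc crossing $e$ at two points, with monodromies $y,z$, and let $\eta$ be the half twist of $D$ exchanging these points. The power $\eta^n$ preserves the pair $(y,z)$ exactly when the alternating products $yzy\cdots$ and $zyz\cdots$ of length $|n|$ agree. In that case $\eta^n$ lifts to a homeomorphism of $p^{-1}(D)$ fixing the boundary. Inserting the braid $\eta^n$ into $e$ then cuts $N$ along $p^{-1}(D)$ and reglues by the lift. The edge $e$ remains a single arc if $n$ is even, or if the two crossings have opposite signs. The monodromy group remains $\Alt(d)$, since the change takes place near an arc.

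\begin{lem}\label{position}
Let $\kappa\subset N$ be a framed knot. There is a disc $D\subset X^\circ$, crossing $e$ twice with opposite signs, such that $\kappa$ is isotopic to the boundary component of $p^{-1}(D)$ in sheet $1$, with the surface framing. For some sheet $a$, the monodromy $y$ takes $1$ to $a$ within a $4$--cycle, and $z$ takes $a$ to $1$ within a $4$--cycle. Keeping $z$ and $a$ fixed, we may take $y$ to be any colour with this property.
\end{lem}

\begin{proof}
In general position, $p$ maps $\kappa$ homeomorphically to a framed knot $L\subset X^\circ-e$. Pushing $\kappa$ across a lift of an edge labelled $n$ multiplies $L$ by a conjugate of $\mu^{\pm n}$, and any conjugate can be obtained. So we may assume that $L$ is null-homotopic in $X^\circ$.

A crossing change of $L$ is a finger move along an arc $\delta$ from $L$ to itself. Pushing $\delta$ across $e$ does not affect the resulting knot type in $X^\circ$, but changes the monodromy of $\delta$ at will. So we can arrange that the lift of $\delta$ starting on $\kappa$ does not end on $\kappa$. The finger move then lifts to an isotopy of $\kappa$. In this way we can unknot $L$ in $X^\circ$ and change its framing by any even number.

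To change the parity of the framing, push $\kappa$ across a lift of $e$ of local degree $4$. This is a band sum with a meridian of framing $0$. The image of that meridian is a connected closed $4$--braid in a small ball, with its blackboard framing, which is odd. Thus we may assume that $L$ bounds a disc $D\subset X^\circ$ that is transverse to $e$ and induces the framing.

Choose a basepoint on $L$ over which $\kappa$ lies in sheet $1$, and disjoint arcs in $D$ from it to the points of $D\cap e$. These give a word of colours $(x_1,\dots,x_n)$ whose product fixes $1$. The \emph{current sheet} after $j$ letters is $1x_1\cdots x_j$. The following operations preserve the framed isotopy class of $\kappa$.
\begin{enumerate}
\item Replace adjacent letters $(u,v)$ by $(uvu^{-1},u)$ or $(v,v^{-1}uv)$. This only changes the arcs.
\item Insert $(u,u^{-1})$, by a finger move of the interior of $D$ across $e$. The two new crossings have opposite signs.
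\item Insert or delete a letter that fixes the current sheet. This pushes $\partial D$ across $e$, and pushes $\kappa$ across an unbranched lift of $e$.
\end{enumerate}
Every colour is available for the insertions. Indeed, loops can be pushed off $D$ across $\partial D$, so the complement of $D$ has full monodromy group.

Begin by inserting $(y,z)=(y,y^{-1})$ at the front, where $y$ takes $1$ to a sheet $a$ within a $4$--cycle. Suppose inductively that the word begins $(y,z,x,\dots)$, where $y$ takes $1$ to $a$ and $z$ takes $a$ to $i$, both within $4$--cycles. If $x$ moves $a$, choose $a'\notin\{1,i\}$ fixed by $x$, and a colour $u$ that fixes $1$ and $i$ and takes $a'$ to $a$. The operations
\[ (y,z)\to(u,y,z)\to(uyu^{-1},uzu^{-1},u)\to(uyu^{-1},uzu^{-1}) \]
replace $a$ by $a'$. So we may assume that $x$ fixes $a$. Then
\[ (y,z,x)\to(y,x,x^{-1}zx)\to(y,x^{-1}zx) \]
shortens the word and preserves the inductive hypothesis. In the end only the two inserted crossings remain.

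Finally, for a colour $u$ fixing $1$ and $a$ we have $(y,z)\to(u,y,z)\to(uyu^{-1},u,z)\to(uyu^{-1},z)$. Such colours generate the alternating group on the other $d-2$ sheets, which acts transitively on the possible $y$.
\end{proof}

\begin{lem}\label{surgery}
Any integral surgery on a knot in $N$ can be realized by changing $e$.
\end{lem}

\begin{proof}
Put a framed knot $\kappa$ in the position of Lemma~\ref{position}. Write
\[ z=(a\,1\,b\,c)\,\rho,\qquad y=(1\,a\,b'\,c')\,\rho', \]
choosing $b',c'$ fixed by $z$, and $\rho'$ to fix the six named sheets. On those sheets $yz=(a\,b'\,c'\,b\,c)$. So they form an annulus in $p^{-1}(D)$ with core $\kappa$, whose boundary circles have degrees $1$ and $5$ over $\partial D$. On these sheets
\[ yzyzy=(1\,a)(b\,b')(c\,c')=zyzyz, \]
so $\eta^5$ lifts to the annulus. Its square is the fifth power of the Dehn twist about $\partial D$, which lifts to $5+1$ Dehn twists about $\kappa$. Hence $\eta^5$ lifts to three Dehn twists.

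First choose $\rho'$ so that each nontrivial cycle of $\rho$ shares exactly one letter with its own cycle of $\rho'$ of the same length, and the supports are otherwise disjoint. Such a pair of $\ell$--cycles gives a disc in $p^{-1}(D)$. Its two alternating products of length $2\ell-1$ agree, as both equal the involution that exchanges the two cycles and fixes their common letter. Let $n$ be the product of $5$ and the numbers $2\ell-1$. Then $\eta^{\pm n}$ lifts, and the lift is isotopically trivial on the discs. This realizes $\pm1/q$ surgery on $\kappa$, where $q=3n/5$ is odd.

Next choose $\rho'$ with support disjoint from that of $\rho$. Shrink $D$ to a band joining the two crossings, and give the band a half twist about its core. The new band $D'$ has monodromies $y,z^{-1}$, and on the six sheets $yz^{-1}=(1\,c\,b)(a\,b'\,c')$. So $p^{-1}(D')$ consists of discs and one annulus, whose boundary circles both have degree $3$. The annulus has the same core as before, and its framing differs from the old one by a constant independent of $\kappa$. Since $(yz^{-1})^3$ commutes with $y$ and $z$, three full twists of $D'$ lift, and they give two Dehn twists on the annulus. The framing of $\kappa$ was arbitrary, so this realizes $\pm1/2$ surgery on any framed knot.

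Surgeries $1/q_1,1/q_2,\dots$ on parallel copies of a framed knot, pushed off along the framing, amount to $1/\sum q_i$ surgery on it. As $q$ is odd, we obtain $+1$ surgery with respect to any framing.
\end{proof}

By Lemma~\ref{surgery} we may assume that $N=W$, rel boundary. The set $p^{-1}(C)$ is a union of arcs, each made of two lifts of a spoke. Over the second and third cusps these arcs still realize the desired pairing, but over the first we have lost track of it.

\begin{lem}\label{pairing}
Without changing $N$, we can change $e$ so that its lifts realize any pairing of the punctures over the first cusp that preserves kind.
\end{lem}

\begin{proof}
Take a short subarc of $e$ next to $\partial X$. Its lifts correspond to the punctures, that is, to the cycles of $\sigma$. Join two of its points by an arc that closes up to a loop with monodromy $u$, and thicken this arc to a disc $D$. The monodromies on $D$ are $\sigma$ and $\tau=u\sigma^{\pm1}u^{-1}$, and $\tau$ can be any colour. Suppose that $p^{-1}(D)$ is a union of discs and that $(\sigma\tau)^n$ commutes with $\sigma$ and $\tau$. Then $n$ full twists along $D$ leave $N$ unchanged. They reconnect the lifts of the two strands according to the action of $(\sigma\tau)^{\pm n}$ on the cycles of $\sigma$ and on those of $\tau$.

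Let $c,c'$ be cycles of $\sigma$ of equal length $\ell>1$. Choose $\tau$ so that one of its $4$--cycles has a pair of opposite letters in $c$ and $c'$, and so that $\sigma$ fixes every other letter moved by $\tau$. Then $p^{-1}(D)$ is a union of discs, and one of them has $2\ell+2$ sheets and involves $c$ and $c'$. On those sheets $(\sigma\tau)^{\ell+1}$ is the half turn that exchanges $c$ and $c'$, and it commutes with $\sigma$ and $\tau$. On the other discs $\sigma$ or $\tau$ is trivial. So $\ell+1$ full twists transpose the lifts $c$ and $c'$ and fix all other branched lifts. This gives any desired pairing of the branched lifts.

Now let $S$ be the support of $\sigma$, and choose $u$ with $S$, $Su$ and $Su^{-1}$ disjoint. One full twist fixes the branched lifts. It permutes the unbranched ones by a product of two colours, with supports $Su$ and $Su^{-1}$. Conjugating $u$ by permutations of the fixed points of $\sigma$ gives every conjugate of this nontrivial permutation. So we obtain all even permutations of the unbranched lifts, and these act transitively on their pairings.
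\end{proof}

\begin{proof}[Proof of the Proposition]
We now have $N=W$, with the desired pairing. Join $e$ to itself by an arc $\alpha$ such that the meridians at its ends, compared along $\alpha$, have monodromies with disjoint supports. The homotopy of Lemma~\ref{hyp} preserves this property. Let $n$ be a multiple of the order of $\sigma$, and perform $1/n$ surgery on $J'$ and $J$. Both slopes have trivial monodromy, so the surgery lifts to a Dehn filling of $N-p^{-1}(C\cup J\cup J')$. This filling is hyperbolic for large $n$.

The surgery on $J'$ is a twist along a disc that misses $\Gamma$. It only replaces the disc bounded by $J$ with another disc containing $\alpha$. The surgery on $J$ inserts $n$ full twists along this disc. As in the proof of Lemma~\ref{pairing}, these twists do not change $N$. They do not change the pairing either, because $\sigma^n=1$. Fact~\ref{rigid} identifies the boundary metric.
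\end{proof}

To assemble the knot we need two punctured surfaces. The first supplies unbranched sheets. The product of $(1\,3\,5\,7)(2\,4\,6\,8)$ and $(1\,2\,\cdots\,64)$ is the $64$--cycle $(1\,4\,7\,2\,5\,8\,3\,6\,9\,10\cdots64)$. These permutations define a $64$--fold covering of $S(\infty,\infty,\infty)$ of genus $3$. Let $\Theta$ be a connected $6$--fold cover of it that is unbranched at the punctures. Then $\Theta$ has degree $384$, and its monodromy about the first cusp moves $48$ letters. Its punctures have kinds
\begin{equation}\label{kinds}
(1,1),\quad(1,4),\quad(2,64),\quad(3,64),
\end{equation}
each occurring an even number of times.

The second surface mixes the kinds. We use standard facts about the congruence subgroups $\Gamma_0(n)$ \cite[Chapter 3]{DS}. The quotient $\mathbb H^2/\Gamma_0(4)$ is $S(\infty,\infty,\infty)$. We number its cusps $\infty,\frac12,0$ as $1,2,3$; their widths are $1,1,4$. Its $16$--fold cover $\Sigma_0=\mathbb H^2/\Gamma_0(64)$ has genus $3$ and $12$ cusps. Say that the cusp $a/c$ has \emph{level} $j$ if $\gcd(c,64)=2^j$. Its width is then $64/\gcd(64,4^j)$. The Fricke involution $z\mapsto-1/(64z)$ is an isometry of $\Sigma_0$ that exchanges levels $j$ and $6-j$.

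Let $m$ be a common multiple of $12$ and of twice the degree of each $\partial A_i$ over its turnover. Choose a connected $5m$--fold cover $\Sigma\to\Sigma_0$ that has, over each cusp, $m$ punctures of local degree $1$ and $m$ of local degree $4$. For instance, give the twelve cusps mutually inverse monodromies in pairs, and give one handle generator a $5m$--cycle.

Let $\beta_1\colon\Sigma\to\Sigma_0\to S(\infty,\infty,\infty)$ be the composite, and let $\beta_2$ be the composite with the Fricke involution inserted. Both have degree $80m$, and they induce the same metric on $\Sigma$. A puncture of local degree $w\in\{1,4\}$ over a cusp of level $j$ has the following kinds.
\[
\begin{array}{c|ccccccc}
j&0&1&2&3&4&5&6\\ \hline
\beta_1&(3,16w)&(2,16w)&(1,4w)&(1,w)&(1,w)&(1,w)&(1,w)\\
\beta_2&(1,w)&(1,w)&(1,w)&(1,w)&(1,4w)&(2,16w)&(3,16w)
\end{array}
\]

Embed the closed surface $\Sigma$ in $M$ as the boundary of a handlebody. From each side remove $5m$ disjoint handlebodies with boundary $\Theta$, which we call \emph{caps}. From the first side also remove disjoint copies of the blocks, taking enough copies of each $A_i$ that their boundaries have total degree $2000m$ over their turnover. This is possible because blocks embed in a ball. Let $W_1$ and $W_2$ be what remains of the two sides; both are connected.

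For $\nu=1,2$, use the covering $\beta_\nu$ on $\Sigma\subset\partial W_\nu$. The punctured part of $\partial W_\nu$ has degree
\[ d=80m+5m\cdot384=2000m, \]
and its monodromy about the first cusp moves at most $80m+5m\cdot48=320m<d/6$ letters. The parity conditions hold by the choice of $m$. So the Proposition applies to $W_1$ and $W_2$. It also applies to each cap.

Choose in each of these pieces a pairing of the punctures that preserves kind. The resulting arcs form a link $K\subset M$, whose number of components depends only on the pairings. Choose the pairings to minimize this number. Then in any one piece, all arcs of the same kind lie on the same component. Otherwise, exchanging the partners of two such arcs would merge two components.

Level $3$ of the table shows that the arcs of kind $(1,w)$ in $W_1$ and in $W_2$ lie on one component, for each $w\in\{1,4\}$. Levels $2$ and $4$ then put the kinds $(1,1)$, $(1,4)$ and $(1,16)$ of both pieces on a single component. Levels $0,1,5,6$ put all the remaining kinds of the table on it. The kinds \eqref{kinds} occur in both rows of the table, so this component contains every arc in $W_1\cup W_2$. Every arc in a cap meets one of those arcs. Hence $K$ is a knot.

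By the Proposition, the arcs can be chosen so that their complement in each piece is hyperbolic, with the given boundary metric. These pieces and the blocks are therefore glued by isometries of their totally geodesic boundaries. The result is a complete finite-volume hyperbolic metric on $M-K$ in which the blocks are isometrically embedded. This proves Theorem~\ref{cusped}.

\section{Further directions}

Every surface produced here covers a turnover, and in each genus only finitely many hyperbolic surfaces do so. The theorems settle which genera occur, but say little about which metrics occur.

\begin{ques}
For a fixed $g\geq2$, do infinitely many nonisometric closed hyperbolic surfaces of genus $g$ embed totally geodesically in hyperbolic knot complements in $S^3$? Are such surfaces dense in moduli space?
\end{ques}

The difficulty for our method lies on the side of the surface away from the knot. That side is compact, so it has no edge labelled $\infty$ to twist. There Lemma~\ref{homology} controls homology but not topology.

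Our knots are also very large, and their complements contain many copies of each block. We do not know whether infinitely many knot complements contain exactly one closed embedded totally geodesic surface. Finally, the examples of \cite{DGH} have hidden symmetries, because each covers a single orbifold with a rigid cusp. Ours are glued from covers of several different orbifolds, and the construction does not decide whether infinitely many knot complements have hidden symmetries.

\begin{thebibliography}{99}

\bibitem{Ad} C\,C Adams, \emph{Thrice-punctured spheres in hyperbolic 3--manifolds}, Trans. Amer. Math. Soc. 287 (1985) 645--656

\bibitem{AS} C Adams, E Schoenfeld, \emph{Totally geodesic Seifert surfaces in hyperbolic knot and link complements I}, Geom. Dedicata 116 (2005) 237--247

\bibitem{BE} I Berstein, A\,L Edmonds, \emph{On the construction of branched coverings of low-dimensional manifolds}, Trans. Amer. Math. Soc. 247 (1979) 87--124

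\bibitem{DeB} J DeBlois, \emph{Totally geodesic surfaces and homology}, Algebr. Geom. Topol. 6 (2006) 1413--1428

\bibitem{DGH} J DeBlois, A Gharagozlou, N\,R Hoffman, \emph{Knot complements decomposing into prisms}, arXiv:2507.01263

\bibitem{DS} F Diamond, J Shurman, \emph{A first course in modular forms}, Graduate Texts in Mathematics 228, Springer (2005)

\bibitem{FMP} R Frigerio, B Martelli, C Petronio, \emph{Complexity and Heegaard genus of an infinite class of compact 3--manifolds}, Pacific J. Math. 210 (2003) 283--297

\bibitem{Hi} H\,M Hilden, \emph{Three-fold branched coverings of $S^3$}, Amer. J. Math. 98 (1976) 989--997

\bibitem{IO} K Ichihara, M Ozawa, \emph{Accidental surfaces in knot complements}, J. Knot Theory Ramifications 9 (2000) 725--733

\bibitem{Ka} A Kawauchi, \emph{Almost identical imitations of $(3,1)$--dimensional manifold pairs and the branched coverings}, Osaka J. Math. 29 (1992) 299--327

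\bibitem{Le} C\,J Leininger, \emph{Small curvature surfaces in hyperbolic 3--manifolds}, J. Knot Theory Ramifications 15 (2006) 379--411

\bibitem{LW} C\,J Leininger, Y Wu, \emph{Filling knots and essential geodesic systole}, arXiv:2610.36259

\bibitem{Mat} S Matveev, \emph{Algorithmic topology and classification of 3--manifolds}, Springer (2003)

\bibitem{MR} W Menasco, A\,W Reid, \emph{Totally geodesic surfaces in hyperbolic link complements}, from: ``Topology '90'', de Gruyter (1992) 215--226

\bibitem{Mo} J\,M Montesinos, \emph{Three-manifolds as 3--fold branched covers of $S^3$}, Quart. J. Math. Oxford 27 (1976) 85--94

\bibitem{Mor} J\,W Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, from: ``The Smith conjecture'', Academic Press (1984) 37--125

\bibitem{My} R Myers, \emph{Excellent 1--manifolds in compact 3--manifolds}, Topology Appl. 49 (1993) 115--127

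\bibitem{Oe} U Oertel, \emph{Closed incompressible surfaces in complements of star links}, Pacific J. Math. 111 (1984) 209--230

\bibitem{PP} L Paoluzzi, J Porti, \emph{Hyperbolic isometries versus symmetries of links}, Topology Appl. 156 (2009) 1140--1147

\bibitem{Ro} J Roberts, \emph{Kirby calculus in manifolds with boundary}, Turkish J. Math. 21 (1997) 111--117

\bibitem{Th} W\,P Thurston, \emph{The geometry and topology of 3--manifolds}, Princeton lecture notes (1978--1980)

\end{thebibliography}

\end{document}
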